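\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\hh}{\widehat h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[A subexponential height gap]{A subexponential height gap for finite subsets of $GL_d(\Qb)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Breuillard's height gap theorem bounds from below, by a constant $\varepsilon(d)>0$, the normalized height of any finite subset of $GL_d(\Qb)$ generating a non virtually solvable group. We show that one may take $\varepsilon(d)=\exp(-d^{1/2+o(1)})$. For neat groups we obtain a bound polynomial in $1/d$. Whether a polynomial bound holds for all groups, as Breuillard has asked, remains open. We prove that this question is equivalent to a polynomial form of the Burnside--Schur theorem.
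\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In Lehmer's problem the issue is how fast the height of an algebraic number can decay with its degree. In the non commutative analogue introduced by Breuillard \cite{Br}, the degree plays no role: there is a lower bound depending only on the size $d$ of the matrices. This paper is about how fast that bound can decay with $d$.

\bigskip

\textit{Definitions.}

Let $K$ be a number field. For a place $v$ of $K$, let $n_v$ be the local degree and let $|\cdot|_v$ extend the usual absolute value of $\mathbb R$ or $\mathbb Q_p$. For a finite set $F\subset GL_d(K)$, the \textbf{joint spectral radius} at $v$ and the \textbf{normalized height} are
\[
R_v(F)=\lim_{n\to\infty}\max_{g\in F^n}\|g\|_v^{1/n},\qquad
\hh(F)=\frac1{[K:\mathbb Q]}\sum_v n_v\log^+R_v(F).
\]
They do not depend on the chosen norms, and $\hh(F)$ does not depend on $K$. Let $\varepsilon(d)$ be the infimum of $\hh(F)$ over all finite $F\subset GL_d(\Qb)$ generating a non virtually solvable group.

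\bigskip

\textit{The height gap and the dimension.}

The main theorem of \cite{Br} states that $\varepsilon(d)>0$. Its proof is effective in principle, but no estimate is given there. Chen, Hurtado and Lee \cite{CHL} found a second proof, for symmetric $F$. Their lower bound involves the length of an almost law on $U(d)$, for which they quote an estimate of order $10^{10^d}$, and a further constant coming from escape from subvarieties. They observe that $\varepsilon(d)=O(1/d)$, and they record Breuillard's question \cite[\S 4]{CHL}: is $\varepsilon(d)$ bounded below by a power of $1/d$?

Later work has strengthened the gap in other directions, for instance for $PGL_2$ in \cite{BH}. The uniform spectral gaps of \cite{BB} are explicit in terms of $\varepsilon(d)$. To our knowledge, not even a singly exponential lower bound for $\varepsilon(d)$ has appeared. Our main result is a subexponential one.

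\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $d\ge2$ and every finite $F\subset GL_d(\Qb)$ generating a non virtually solvable group,
\[
\hh(F)\ \ge\ \exp\big(-\sqrt d\;e^{C\sqrt{\log d}}\big).
\]
In particular $\varepsilon(d)\ge\exp(-d^{1/2+o(1)})$.
\end{theorem}

Roots of unity are the only obstacle to a polynomial bound.

\begin{theorem}\label{poly}
There is an absolute constant $C$ with the following properties. Let $F\subset GL_d(\Qb)$ be finite and generate a non virtually solvable group $\Gamma$.

$(i)$ Suppose that no element of $\Gamma$ has two distinct eigenvalues whose ratio is a root of unity (this holds if $\Gamma$ is neat). Then $\hh(F)\ge d^{-C}$.

$(ii)$ Suppose that the Zariski closure of $\Gamma$ is a connected, almost simple, irreducible subgroup of $SL_d$. If some element of $F^k$ has an eigenvalue which is not a root of unity, then $\hh(F)\ge k^{-1}d^{-C}$.
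\end{theorem}

\bigskip

\textit{Consequences, and what remains open.}

Let $N(d)$ be the least $N$ with the following property: whenever a finite set $F\subset GL_d(\Qb)$ contains $1$ and generates a non virtually solvable group, some element of $F^N$ has an eigenvalue which is not a root of unity. The finiteness of $N(d)$ is a uniform Burnside--Schur theorem, proved in \cite{Br}.

\begin{corollary}\label{schur}
For an absolute constant $C$ and all $d\geq 2$,
\[
d^{-C}\le \varepsilon(d)N(d)\le d^{C}(1+\varepsilon(d)).
\]
In particular $N(d)\le\exp(d^{1/2+o(1)})$. Moreover $\varepsilon(d)$ is bounded below by a power of $1/d$ if and only if $N(d)$ is bounded above by a power of $d$.
\end{corollary}

We do not settle Breuillard's question in general. The exponent $1/2$ enters our argument at three separate places: twice in Proposition \ref{spectrum}$(b)$, and once more when Propositions \ref{small} and \ref{growth} are compared. The bound resembles the estimate $\exp(n^{1/2+o(1)})$ of Babai and Seress \cite{BS} for the diameter of the symmetric group $S_n$.

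\bigskip

\textit{Outline of the proof of Theorem \ref{main}.}

We reduce to a Zariski-dense subgroup of a simple group. Assuming that the height is tiny, we study a word ball of large radius $n$ in three steps.

First we show that the ball consists of torsion elements, with controlled orders. At the infinite places, a spectral projection $P$ of an element of the ball is nearly orthogonal. So its commutator with a conjugate of $P$ has norm at most about $1/2$. The product formula then forces $P$ to have denominators, and these can only come from eigenvalue ratios that are roots of unity of small order. The analysis in an eigenbasis goes back to \cite{Br}. The use of a quantity that is small at almost every infinite place is as in \cite{CHL}.

Next we show that the ball has at most $\exp(d^{1+o(1)})$ elements, whatever the number field. For this we bound the rank of the matrices $(\tr(gh^{-1})^k)_{g,h}$. Their minors are highly divisible because of Frobenius congruences, in the spirit of Dobrowolski \cite{Do}. The result is an analogue over $\Qb$ of the count of short vectors in integral lattices in \cite{RS}.

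Finally we work at one infinite place where the group is unbounded, and show that the ball has at least $\exp(d^{-o(1)}\log^2n)$ elements. A harmonic cocycle spread over $r$ dimensions produces about $n^r$ elements, and torsion forces $r$ to be at least about $\log n$. This step draws on the proofs of Gromov's theorem in \cite{Kl,ST,Oz}, on the entropy inequality of \cite{BDKY}, and on the Bieberbach--Frobenius proof of Jordan's theorem. Comparing the two counts gives $\log n\le d^{1/2+o(1)}$.

\bigskip

\textit{Outline of the paper.}

Section \ref{S2} constructs almost invariant norms. Section \ref{S3} states the three steps above as propositions, and Section \ref{S4} contains the reductions. The local step is proved in Section \ref{S5} and the two global steps in Section \ref{S6}. Section \ref{S7} deduces the results of this introduction.

\section{Heights and almost invariant norms}\label{S2}

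Throughout, $d\ge2$. The letters $C,c$ denote absolute positive constants which may change from line to line. We write $\int\phi_v$ for $[K:\mathbb Q]^{-1}\sum_vn_v\phi_v$, and $\int_\infty$, $\int_f$ for the parts of this sum over the infinite and the finite places. The infinite places have total mass $1$, and so do the places above any given prime. We enlarge $K$ whenever necessary. The Weil height of $\alpha$ is $h(\alpha)=\int\log^+|\alpha|_v$. We write $\Lambda_v(F)$ for the largest absolute value at $v$ of an eigenvalue of an element of $F$.

Clearly $\hh(F^n)=n\hh(F)$ and $\hh(F\cup\{1\})=\hh(F)$. We shall use three further facts from \cite{Br} (Lemma 2.1 with Proposition 2.7, Proposition 3.2, and Lemma 4.10).

\begin{itemize}
\item[(F1)] At a finite place, $R_v(F)=\max_{q\le d^2}\Lambda_v(F^q)^{1/q}$. This is also the infimum of $\max_{g\in F}\|g\|_v$ over the sup norms attached to the bases of $\overline{K_v}^{\,d}$.
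\item[(F2)] If $\hh(F)=0$, then $\langle F\rangle$ is virtually unipotent.
\item[(F3)] If $1\in F$, a subgroup of index $k$ in $\langle F\rangle$ is generated by a subset of $F^{2k-1}$.
\end{itemize}

Call a finite set $S\subset SL_d(\Qb)$ \textbf{reduced} if it satisfies two conditions. First, the Zariski closure $\GG$ of $\langle S\rangle$ is connected, almost simple and irreducible. Second, $|S|\le d^{a}$, where $a$ is the absolute constant of Lemma \ref{subset} below. We write $B_n=(S\cup S^{-1}\cup\{1\})^n$.

\begin{lemma}\label{norms}
Let $S$ be reduced and $\hh(S)<h\le1$. There are norms $\|\cdot\|_v$ on $\overline{K_v}^{\,d}$, Hermitian at the infinite places and sup norms in suitable bases at the finite places, and numbers $\delta_v\ge0$, almost all zero, such that
\[
\|s^{\pm1}\|_v\le e^{\delta_v}\quad(s\in S),\qquad \int\delta_v\le d^C\sqrt h .
\]
\end{lemma}

\begin{proof}
At the finite places use (F1) and $\|s^{-1}\|_v\le\|s\|_v^{d-1}$.

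At the infinite places choose $\tau_v>R_v(S)^2\geq 1$ with $\int_\infty\log\tau_v\le2h$. Fix $v$ and write $\tau=\tau_v$. The operator $\Phi(X)=|S|^{-1}\sum_ss^*Xs$ has spectral radius less than $\tau$. So $Q=\sum_{j\ge0}\tau^{-j}\Phi^j(1)$ is positive definite, and $\Phi(Q)\le\tau Q$. In a $Q$-orthonormal basis this reads $\sum_ss^*s\le|S|\tau$.

Put $\varphi(x)=x-1-\log x\ge0$, and let $x_i(s)$ be the eigenvalues of $s^*s$. Their product is $1$, so taking traces gives
\[
\sum_{s,i}\varphi(x_i(s))\le d|S|(\tau-1).
\]
If $\log\tau\le1/(d|S|)$, it follows that $|\log x_i(s)|\le d^C\sqrt{\log\tau}$. Otherwise $\|s^{\pm1}\|\le(|S|\tau)^{d/2}\le\tau^{d^C}$. So we may take $\delta_v=d^C(\sqrt{\log\tau_v}+\log\tau_v)$. Now apply Cauchy--Schwarz.
\end{proof}

The next lemma is essentially \cite[Lemma 5.3]{Br}.

\begin{lemma}\label{triang}
Let $g\in GL_m(\CC)$ satisfy $|\det g|=1$ and $\|g\|\le e^t$, with $t\le1/2$. Then $g=D+N$, where $D$ is normal with the same eigenvalues as $g$, and $\|N\|\le2\sqrt{mt}$. In particular
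\[
\|(z-g)^{-1}\|\le(\operatorname{dist}(z,\spec g)-\|N\|)^{-1}
\]
whenever the right-hand side is positive.
\end{lemma}

\begin{proof}
Triangularize $g$ in an orthonormal basis and let $D$ be the diagonal part. Then $\|D\|_{HS}^2\ge m$, so $\|N\|_{HS}^2\le m(e^{2t}-1)\le4mt$.
\end{proof}

We need escape from subvarieties \cite{EMO} only in a linear form (compare \cite{BB}).

\begin{lemma}\label{escape}
Let $S$ be reduced. A matrix coefficient of an $m$-dimensional representation of $\GG$ which vanishes on $B_{m^2}$ vanishes on $\GG$.
\end{lemma}

\begin{proof}
The linear spans of the images of the $B_j$ increase strictly until they stabilize, and they have dimension at most $m^2$.
\end{proof}

\section{Statement of the results}\label{S3}

The theorems rest on three propositions. In the first two, $C_1$ is a large absolute integer, $J=d^{C_1}$, and the absolute constant $C_0$ is large in terms of $C_1$.

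\begin{proposition}[Torsion]\label{spectrum}
Let $S$ be reduced, $n\ge d^{10}$ and $g\in B_n$.

$(a)$ Suppose $n^2\hh(S)\le d^{-C_0}$. Join two eigenvalues of $g$ if their ratio is a root of unity of order less than $J$. The resulting graph is connected. In particular, as $\det g=1$, the eigenvalues of $g$ are roots of unity.

$(b)$ Suppose $n^2\hh(S)\le\exp(-C_0\sqrt d\log d)$. Then $g$ is diagonalizable, and every ratio of two of its eigenvalues has order at most $\exp(C_0\sqrt d\log^2d)$.
\end{proposition}

\begin{proposition}[Small balls]\label{small}
Under the hypothesis of Proposition \ref{spectrum}$(b)$,
\[
\log|B_{\lfloor n/2\rfloor}|\le Cd\log^4d .
\]
\end{proposition}

\begin{proposition}[Growth]\label{growth}
There is an absolute constant $C_2$ with the following property. Let $S\subset SL_d(\CC)$, with $|S|\le d^a$, generate an irreducible group $\Gamma$ which preserves no positive definite Hermitian form. Let $M\ge e^{\sqrt d}$ and $\log n\ge e^{C_2\sqrt{\log d}}\log M$. Suppose that every element of $B_n$ is diagonalizable, and that its eigenvalue ratios are roots of unity of order at most $M$. Then
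\[
\log|B_{\lfloor n/2\rfloor}|\ \ge\ e^{-C_2\sqrt{\log d}}\log^2n .
\]
\end{proposition}

\section{Preliminary reductions}\label{S4}

A sharper form of the following lemma is in \cite{BB}.

\begin{lemma}\label{subset}
There is an absolute constant $a$ with the following property. Let $\GG\subset SL_d$ be connected and almost simple. Every finite set generating a Zariski-dense subgroup of $\GG$ contains a subset with fewer than $d^a$ elements which does so too.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of $\GG$. At most $d^4$ of the generators already generate the algebra $\operatorname{End}(\mathfrak g)$. A subgroup containing them is irreducible on $\mathfrak g$, so it is finite or Zariski-dense.

Let $H\subset\operatorname{Aut}(\mathfrak g)$ be finite and irreducible, and fix an $H$-invariant Hermitian form. The elements of $H$ at Hilbert--Schmidt distance less than $1/2$ from the identity commute \cite[\S36]{CR}. Their logarithms span an $H$-invariant abelian subalgebra of $\operatorname{Der}(\mathfrak g)=\mathfrak g$, which must be zero. So $H$ is $1/2$-separated, and $|H|\le\exp(d^C)$ by a volume count.

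Now add generators one at a time, each enlarging the image in $\operatorname{Aut}(\mathfrak g)$. After at most $d^C$ steps the image is infinite.
\end{proof}

The next statement is a version of the reduction in \cite[\S4]{Br} in which all losses are polynomial.

\begin{proposition}\label{reduce}
Let $F\subset GL_d(\Qb)$ be finite and generate a non virtually solvable group $\Gamma$. There are an integer $2\le d'\le d$ and a reduced set $S\subset SL_{d'}(\Qb)$ with $\hh(S)\le d^C\hh(F)$. Moreover, every eigenvalue ratio of an element of $\langle S\rangle$ is an eigenvalue ratio of an element of $\Gamma$.
\end{proposition}

\begin{proof}
We may assume $1\in F$. The image of $\Gamma$ in some composition factor of $\Qb^d$ is not virtually solvable, and passing to a subquotient does not increase any $R_v$. So we may assume that $\Gamma$ is irreducible. The identity component of its Zariski closure is then reductive and not solvable. Let $L$ be one of its almost simple factors, of which there are at most $d$.

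Let $\Gamma_0$ consist of the elements of $\Gamma$ which normalize $L$ and induce an inner automorphism of it. Since $|\operatorname{Out}(L)|\le6$, the index of $\Gamma_0$ is at most $6d$. Each $\gamma\in\Gamma_0$ is the product of an element of $L$ and an element centralizing $L$.

Choose an $L$-isotypic component $U\otimes U'$, with $U$ irreducible and nontrivial. Let $\GG$ be the image of $L$ in $SL(U)$, and put $d'=\dim U$. On this component $\gamma$ acts as $\rho(\gamma)\otimes\zeta(\gamma)$, with $\rho(\gamma)\in\GG$. Modulo the centre of $\GG$, the map $\rho$ is a homomorphism with Zariski-dense image. This already gives the assertion on ratios.

By (F3) and Lemma \ref{subset}, there is $F_0\subset F^{12d}\cap\Gamma_0$ with $|F_0|\le d'^a$ such that $S=\rho(F_0)$ is reduced. For $f\in F_0$, let $c(f)$ be a $(\dim U')$-th root of $\det\zeta(f)$. As $\det\rho(f)=1$, we have $|c(f)|_v\le\Lambda_v(f)$. Hence $h(c(f)^{-1})=h(c(f))\le\hh(F_0)$. Since
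\[
\|\zeta(f_1)\cdots\zeta(f_m)\|_v\ge|c(f_1)\cdots c(f_m)|_v ,
\]
we get $R_v(S)\le R_v(F_0)\max_f|c(f)|_v^{-1}$. Summing over $v$,
\[
\hh(S)\le(1+|F_0|)\,\hh(F_0)\le d^C\hh(F).\qedhere
\]
\end{proof}

\section{Local estimates: growth at one infinite place}\label{S5}

In this section we prove Proposition \ref{growth}. A \emph{letter} is one of the $2|S|$ symbols $s^{\pm1}$ with $s\in S$, and $\EE$ denotes the average over independent uniform letters. A word is a finite sequence of letters, and we use the same symbol for its value in $\Gamma$. Let $\HH$ be the Euclidean space of Hermitian $d\times d$ matrices with the Hilbert--Schmidt norm $|\cdot|$. Put $\pi(g)X=gXg^*$.

\subsection{An almost harmonic cocycle}

\begin{lemma}\label{cocycle}
After conjugating $S$, there is a map $b:\Gamma\to\HH$ such that
\[
b(gh)=b(g)+\pi(g)b(h),\qquad b(g)\in(\pi(g)-1)\HH ,
\]
\[
\EE|b(s)|^2=1,\qquad|\EE b(s)|\le n^{-1/3},\qquad \max_s\|\pi(s)\|\le\exp(n^{-1/3}).
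\]
\end{lemma}

\begin{proof}
The operator $\Phi=\EE\pi(s)$ preserves the cone of positive semidefinite matrices. So it has an eigenvector in this cone whose eigenvalue $\theta$ is the spectral radius. The range of this eigenvector is $\Gamma$-invariant, so it is positive definite. After a conjugation we have $\EE ss^*=\theta\cdot1$.

For $j\le n$ we have $\tr\Phi^j=\EE|\tr(s_1\cdots s_j)|^2\le d^2$. Put $m=\lfloor n/d^2\rfloor$. By Newton's identities, the $k$-th coefficient of the characteristic polynomial of $\Phi^m$ has modulus at most $d^{2k}$. Hence $\theta^m\le2d^2$, and $\theta\le1+d^C/n$.

Let $x_i(s)$ be the eigenvalues of $ss^*$, and let $\varphi$ be as in the proof of Lemma \ref{norms}. Then $\EE\sum_i\varphi(x_i(s))=d(\theta-1)$. So all the $x_i(s)$ are close to $1$, and $\delta^2:=\EE|ss^*-1|^2$ is comparable to $d(\theta-1)$. Thus $\delta\le d^Cn^{-1/2}$. Also $\delta>0$, because $\Gamma$ is not unitary.

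Set $b(g)=(\pi(g)1-1)/\delta$. Then $|\EE b(s)|=(\theta-1)\sqrt d/\delta\le C\delta$ and $\|\pi(s)\|\le1+\sqrt{2|S|}\,\delta$. The other properties are clear.
\end{proof}

\subsection{Choice of an almost invariant subspace}

Let $\eta\ge n^{-1/6}$ be small. An \emph{$\eta$-block} is a nonzero subspace $W\subset\HH$ whose orthogonal projection $P$ satisfies $\|P\pi(s)-\pi(s)P\|\le\eta$ for every letter $s$. To a block we attach
\[
r=\dim W,\qquad \ell=\lfloor\eta^{-1/100}\rfloor,\qquad \xi(s)=P(b(s)-\EE b),\qquad \sigma^2=\EE|\xi(s)|^2 .
\]
For $s\in S$, let $u(s)\in O(W)$ be the orthogonal part in the polar decomposition of $P\pi(s)|_W$. Put $u(s^{-1})=u(s)^{-1}$, and extend $u$ multiplicatively to words. For every letter, both $P\pi(s)$ and $\pi(s)P$ are within $C\eta$ of $u(s)P$.

Let $Q=\EE\,\xi(s)\otimes\xi(s)$. This is a positive semidefinite operator on $W$ of trace $\sigma^2$. Let $\Psi(A)=\EE\,u(s)Au(s)^{-1}$. Finally put $\kappa=2e^{\sqrt{\log d}}$.

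\begin{lemma}\label{block}
There is a block with $\log\ell\ge e^{-C\sqrt{\log d}}\log n$ and $\sigma\ge d^{-C\sqrt{\log d}}$, such that
\begin{equation}\label{spread}
\Big\|\sum_{i<j}\Psi^iQ\Big\|\le C\kappa j\sigma^2/r\qquad\text{for all }j\ge\sqrt\ell .
\end{equation}
\end{lemma}

\begin{proof}
Consider a block for which $\ell$ exceeds a large power of $d$. Put $j_0=\lceil\sqrt\ell\rceil$, $\lambda=1-1/j_0$, and
\[
A=(1-\lambda)\sum_{i\ge0}\lambda^i\Psi^iQ .
\]
Then $\tr A=\sigma^2$ and $\sum_{i<j_0}\Psi^iQ\le4j_0A$. The map $\Psi$ does not increase operator norms. So \eqref{spread} holds if $\|A\|\le\kappa\sigma^2/r$.

Suppose instead that $\|A\|>\kappa\sigma^2/r$. The interval $[\|A\|/2,\|A\|]$ contains an open subinterval of length $\gamma\ge\|A\|/(2r)\geq\sigma^2/(2r^2)$ which is free of eigenvalues of $A$. Let $P'$ be the spectral projection of $A$ above this gap. Its rank lies between $1$ and $2r/\kappa$. For any orthogonal projection $P''$ in $W$ of the same rank,
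\[
\tr(P'A)-\tr(P''A)\ge\tfrac\gamma2\|P'-P''\|_{HS}^2 ,
\]
as one sees by subtracting from $A$ the midpoint of the gap. Since $A=(1-\lambda)Q+\lambda\Psi A$, we get
\begin{align*}
(1-\lambda)\big(\tr P'Q-\tr P'A\big)&=\lambda\big(\tr P'A-\tr P'\Psi A\big)\\
&\ge\tfrac{\lambda\gamma}2\,\EE\|P'-u(s)^{-1}P'u(s)\|_{HS}^2 .
\end{align*}
This has two consequences. First, $\tr P'Q\ge\tr P'A\ge\sigma^2/r$. Second, $P'$ commutes with each $u(s)$ up to an error $d^C\ell^{-1/4}$. So the range of $P'$ is an $\eta^{1/500}$-block, of dimension at most $re^{-\sqrt{\log d}}$, and its $\sigma^2$ is at least $d^{-2}$ times the previous one.

Start from $W=\HH$, with $\eta=n^{-1/6}$ and $\sigma^2\ge1/2$, and iterate. The process stops after at most $2\sqrt{\log d}$ steps. If $C_2$ is large, $\ell$ exceeds the required power of $d$ at every step.
\end{proof}

Fix this block from now on. Taking $C_2$ large, we may assume that $\ell$ exceeds any prescribed power of $M$. As $M\ge e^{\sqrt d}$, the same holds with $d$, $|S|$ or $1/\sigma$ in place of $M$. For words $w$ of length at most $\ell^2$, telescoping gives
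\begin{equation}\label{approx}
\|P\pi(w)-u(w)P\|+\|\pi(w)P-u(w)P\|\le\ell^{-95},\qquad|b(w)|\le\ell^3 .
\end{equation}

Let $\Omega$ be the set of roots of unity of order at most $M$. It has at most $M^2$ elements, and they are at least $M^{-2}$ apart.

\begin{lemma}\label{gap}
Let $w$ have length at most $\ell^2$. Every eigenvalue of $u(w)$ is within $\ell^{-90}$ of $\Omega$. If $\|u(w)-1\|<M^{-2}/2$, then
\[
\|u(w)-1\|\le\ell^{-90}\qquad\text{and}\qquad|Pb(w)|\le\ell^{-80}.
\]
\end{lemma}

\begin{proof}
The complexification of $\pi(w)$ is diagonalizable. Its eigenvalues are the eigenvalue ratios of $w$, so they lie in $\Omega$. By Lemma \ref{triang}, $\pi(w)$ is within $\ell^{-95}$ of a normal operator with the same spectrum. By \eqref{approx}, a unit eigenvector of $u(w)$ is an approximate eigenvector of $\pi(w)$. This gives the first claim. The second follows because $u(w)$ is normal.

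The vector $b(w)$ lies in the sum of the eigenspaces of $\pi(w)$ for the eigenvalues other than $1$. So
\[
y=\frac1{2\pi i}\oint_{|z-1|=M^{-2}/2}(z-\pi(w))^{-1}b(w)\,\frac{dz}{z-1}
\]
satisfies $(1-\pi(w))y=b(w)$ and $|y|\le4M^2\ell^3$. By \eqref{approx},
\[
|Pb(w)|\le(\|u(w)-1\|+\ell^{-95})|y|\le\ell^{-80}.\qedhere
\]
\end{proof}

For words of length at most $\ell$, write $w\sim w'$ if $\|u(w)-u(w')\|<M^{-2}/2$. Lemma \ref{gap}, applied to $w^{-1}w'$, shows that this is an equivalence relation. With \eqref{approx} and the cocycle identity, it also shows that
\begin{equation}\label{same}
w\sim w'\ \Longrightarrow\ |Pb(w)-Pb(w')|\le\ell^{-79}.
\end{equation}
Let $\mathcal N$ be the number of classes. By \eqref{approx}, words with the same value in $\Gamma$ are equivalent. Hence $\mathcal N\le|B_\ell|\le|B_{\lfloor n/2\rfloor}|$.

\subsection{Two estimates for the number of classes}

\begin{lemma}\label{lower}
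$\log\mathcal N\ge c(r/\kappa)\log\ell$.
\end{lemma}

\begin{proof}
Let $\sqrt\ell\le j\le\ell$. Let $w_j=s_1\cdots s_j$ be a random word and $Z_j$ its class. Left multiplication by a letter preserves equivalence and inequivalence. So the Shannon entropies satisfy $H(Z_j\mid s_1)=H(Z_{j-1})$. Therefore $H(Z_j)-H(Z_{j-1})$ is the mutual information $I(s_1;Z_j)$.

Let $p$ be the joint law of $(s_1,Z_j)$ and $q$ the product of its marginals. Then $I(s_1;Z_j)\ge\sum(\sqrt p-\sqrt q)^2$. By Cauchy--Schwarz, every real function $\phi$ satisfies
\begin{equation}\label{hell}
(\EE_p\phi-\EE_q\phi)^2\le2\,I(s_1;Z_j)\,(\EE_p\phi^2+\EE_q\phi^2).
\end{equation}

The martingale $Y_j=\sum_{i\le j}u(w_{i-1})\xi(s_i)$ has covariance $\sum_{i<j}\Psi^iQ$. Moreover $Y_j=\xi(s_1)+u(s_1)Y'$, where $Y'$ is distributed as $Y_{j-1}$ and is independent of $s_1$. For each class $Z$, choose a representative $w$ and put $y(Z)=Pb(w)$. By \eqref{approx} and \eqref{same}, $|y(Z_j)-Y_j|\le\ell^{-70}$.

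Take $\phi(s,Z)=\langle\xi(s),y(Z)\rangle$. Then $\EE_q\phi=0$ and $\EE_p\phi\ge\sigma^2/2$. By \eqref{spread} and the bound $|\xi(s)|^2\le2|S|\sigma^2$, both second moments of $\phi$ are at most
\[
C\sigma^4(|S|+\kappa j/r)\le C\kappa j\sigma^4/r .
\]
So \eqref{hell} gives $H(Z_j)-H(Z_{j-1})\ge cr/(\kappa j)$. Sum over $j$, and use $H(Z_\ell)\le\log\mathcal N$.
\end{proof}

\begin{lemma}\label{upper}
$\log\mathcal N\le Cr^2+2r\log M$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of all $u(w)$ with $w$ of length at most $2\ell$ and $\|u(w)-1\|\le1/50$. The group $O(W)$ is covered by $C^{r^2}$ balls of radius $1/100$. So it suffices to cover $\mathcal A$ by $M^{2r}$ sets of diameter less than $M^{-2}/2$.

For $x\in\mathcal A$ and $\zeta\in\Omega$, let $E_\zeta(x)$ be the spectral projection of $x$, in $W\otimes\CC$, for the eigenvalues near $\zeta$. Then $\|x-\sum\zeta E_\zeta(x)\|\le\ell^{-90}$. A contour integral shows that, for every operator $X$,
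\begin{equation}\label{contour}
\|E_\zeta(x)X-XE_\zeta(x)\|\le8M^2\|xX-Xx\| .
\end{equation}

\emph{Step 1: any $x,y\in\mathcal A$ commute up to $\ell^{-90}$.} Put $y_0=y$ and $y_{i+1}=xy_ix^{-1}y_i^{-1}$. Then $\|y_{i+1}-1\|\le\|y_i-1\|/25$, and $y_i$ comes from a word of length at most $6\cdot2^i\ell$. For $i=\lceil\log_2M\rceil+1$, Lemma \ref{gap} gives $\|y_i-1\|\le\ell^{-90}$. We descend from there to $i=1$.

Suppose $\|y_{i+2}-1\|\le\ell^{-90}$. Then $x$ commutes with $x'=y_ixy_i^{-1}$ up to $\ell^{-90}$. Let $E=E_\zeta(x)$ and $E'=y_iEy_i^{-1}$. Applying \eqref{contour} twice gives $\|EE'-E'E\|\le64M^4\ell^{-90}$. Also $\|E-E'\|\le1/25$. The identity
\[
(E-E')-(E-E')^3=EE'E-E'EE'
\]
now gives $\|E-E'\|\le4\|EE'-E'E\|$. Summing over $\zeta$, we get $\|y_{i+1}-1\|=\|x-x'\|\le\ell^{-80}$. Lemma \ref{gap} improves this to $\ell^{-90}$, which completes the descent.

\emph{Step 2: approximate diagonalization.} By Step 1 and \eqref{contour}, all the projections $E_\zeta(x)$ commute with one another up to $\ell^{-85}$. So a product $\Pi$ of at most $r+1$ factors of the form $E_\zeta(x)$ or $1-E_\zeta(x)$ is within $\ell^{-80}$ of an orthogonal projection. We call the rank of that projection the rank of $\Pi$. It is the integer nearest to $\tr\Pi$.

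Start from the decomposition of the identity with the single term $1$. Replace a term $\Pi$ by the two terms $\Pi E_\zeta(x)$ and $\Pi(1-E_\zeta(x))$ whenever both have positive rank. Ranks add, so the process ends with $1=\Pi_1+\dots+\Pi_m$, where $m\le r$ and each term has at most $r$ factors.

For each $x\in\mathcal A$ and each $i$, exactly one $\zeta_i\in\Omega$ is such that $\Pi_iE_{\zeta_i}(x)$ has positive rank. Hence $\|x-\sum_i\zeta_i\Pi_i\|\le\ell^{-70}$. There are at most $M^{2r}$ tuples $(\zeta_i)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
Lemmas \ref{lower} and \ref{upper} give $r+\log M\ge c\kappa^{-1}\log\ell$. If $C_2$ is large, $\log M$ is at most half of the right-hand side, so $r\ge c\kappa^{-1}\log\ell$. Lemma \ref{lower} then yields $\log\mathcal N\ge c\kappa^{-2}\log^2\ell$. We conclude with the lower bound for $\ell$ in Lemma \ref{block}.
\end{proof}

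\section{Global bounds}\label{S6}

Let $S$ and $n$ be as in Proposition \ref{spectrum}. Fix the norms of Lemma \ref{norms} and put $t_v=n\delta_v$. Then
\begin{equation}\label{tv}
\|g^{\pm1}\|_v\le e^{t_v}\quad(g\in B_n),\qquad\int t_v\le t .
\end{equation}
Here we may take $t=d^{-C_0/3}$ in case $(a)$, and $t=\exp(-\frac13C_0\sqrt d\log d)$ in case $(b)$.

\subsection{Heights of spectral projections}

For $\alpha\ne1$ put $\omega_v(\alpha)=\log^+|1-\alpha|_v^{-1}$. Suppose $\alpha$ is a root of unity of order $q$ and $v$ is a finite place above $p$. Then $\omega_v(\alpha)=(\log p)/\phi(q)$ if $q$ is a power of $p$, and $\omega_v(\alpha)=0$ otherwise; here $\phi$ is Euler's function. In particular
\begin{equation}\label{cyclo}
\int_f\omega_v(\alpha)\le\frac{2\log q}{q}.
\end{equation}

\begin{lemma}\label{vdm}
If $\alpha\in\Qb^\times$ is not a root of unity of order less than $J$, then
\[
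\int_f\omega_v(\alpha)+\int_\infty\log^+\frac1{J|1-\alpha|_v}\ \le\ \frac{\log J}{J-1}+4Jh(\alpha).
\]
\end{lemma}

\begin{proof}
Let $\psi_v$ denote the integrand on the left. The Vandermonde determinant $\Delta=\prod_{0\le i<j<J}(\alpha^j-\alpha^i)$ is nonzero. When $\psi_v>0$, factoring $1-\alpha$ out of each term gives
\[
\log|\Delta|_v\le-\tbinom J2\psi_v+J^3\log^+|\alpha|_v .
\]
When $\psi_v=0$, the same inequality holds at the finite places. By Hadamard's inequality it holds at the infinite places with an extra term $\frac J2\log J$. Now apply the product formula.
\end{proof}

Fix $g\in B_n$. Let $\Sigma$ be the set of its distinct eigenvalues, and let $\alpha$ range over the ratios of distinct elements of $\Sigma$. Note that $h(\alpha)\le2t$. For $T\subset\Sigma$, let $P_T$ be the spectral projection onto the corresponding generalized eigenspaces.

Factor the characteristic polynomial of $g$ as $\chi\chi'$, according to $T$ and its complement. Write $A\chi+A'\chi'=\operatorname{Res}(\chi,\chi')$, where the coefficients of $A$ and $A'$ are minors of the Sylvester matrix. Then $P_T=A'(g)\chi'(g)/\operatorname{Res}(\chi,\chi')$. Hence
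\begin{equation}\label{crude}
\log\|P_T\|_v\le Cd^2(t_v+1_{v|\infty})+d^2\sum_{\lambda\in T,\ \lambda'\notin T}\omega_v(\lambda/\lambda').
\end{equation}

Call an infinite place \emph{good} if $t_v\le\sqrt t$ and $|1-\alpha|_v\ge1/(3J)$ for every $\alpha$. A root of unity $\alpha\ne1$ of order less than $J$ always satisfies $|1-\alpha|_v\ge4/J$. So by Lemma \ref{vdm}, the other infinite places, which we call \emph{bad}, have mass at most $\sqrt t+3d^2(\log J)/J$. By the same lemma, if $C_1$ and $C_0$ are large,
\begin{equation}\label{bad}
\int_{\rm bad}\Big(1+t_v+\sum_\alpha\omega_v(\alpha)\Big)\le J^{-1/2}.
\end{equation}

At a good place, Lemma \ref{triang} gives $g=D+N$ with $\|N\|_v\le\nu:=2\sqrt d\,t^{1/4}$. Distinct eigenvalues are at least $1/(4J)$ apart. Integrate the resolvent over circles of radius $1/(8J)$ and $2\nu$ around the eigenvalues. This gives
\begin{equation}\label{good}
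\|P_T-\Pi_T\|_v\le16dJ\nu,\qquad\|(g-\lambda)^jP_{\{\lambda\}}\|_v\le2(2\nu)^j\quad(j\ge0),
\end{equation}
where $\Pi_T$ is the corresponding spectral projection of $D$, which is orthogonal.

\begin{lemma}\label{proj}
If $\emptyset\ne T\ne\Sigma$, then $\int_f\log\|P_T\|_v\ge1/5$.
\end{lemma}

\begin{proof}
Write $P=P_T$ and $X(x)=PxPx^{-1}-xPx^{-1}P$. We first claim that $\tr X(x)^2$ does not vanish identically on $\GG$.

The semisimple part of $g$ lies in a maximal torus of $\GG$. Choose a maximal compact subgroup $G_c$ of $\GG(\CC)$ which meets this torus in a Zariski-dense subgroup. For a $G_c$-invariant Hermitian form, $P$ is self-adjoint, so $X(x)$ is skew-adjoint for $x\in G_c$. If the claim failed, $P$ would commute with all its $G_c$-conjugates. Then $\tr(PxPx^{-1})$ would be an integer, hence equal to $\tr P$ on the connected group $G_c$. This forces $xPx^{-1}=P$ for all $x\in G_c$, which contradicts irreducibility.

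The function $\tr X(x)^2$ is a matrix coefficient of a representation of dimension $d^4+d^2$. By Lemma \ref{escape}, there is $x\in B_{d^{10}}$ such that $X(x)$ has an eigenvalue $z\ne0$. We estimate $z$ at every place.

The commutator of two orthogonal projections has norm at most $1/2$. At a good place $x$ is within $C\sqrt t$ of a unitary matrix, so \eqref{good} gives $|z|_v\le0.6$. By \eqref{crude} and \eqref{bad}, the bad places contribute at most $Cd^2J^{-1/2}$ to $\int\log|z|_v$. At a finite place, $\log|z|_v\le2\log\|P\|_v+2t_v$. Since $\log0.6<-1/2$, the product formula gives the result.
\end{proof}

\subsection{Proof of Proposition \ref{spectrum}}

\emph{Part $(a)$.} Suppose that a connected component $T$ of the graph is not all of $\Sigma$. By \eqref{crude} and Lemma \ref{vdm},
\[
\int_f\log\|P_T\|_v\le Cd^2t+d^4\Big(\frac{\log J}{J-1}+8Jt\Big)<\frac15 .
\]
This contradicts Lemma \ref{proj}.

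\medskip

\emph{Part $(b)$: diagonalizability.} Let $m$ be the largest size of a Jordan block of $g$, attained at the eigenvalue $\lambda$, and suppose $m\ge2$. Then
\[
Z=(g-\lambda)^{m-1}P_{\{\lambda\}}=(g-\lambda)^{m-1}\prod_{\lambda'\ne\lambda}\Big(\frac{g-\lambda'}{\lambda-\lambda'}\Big)^m
\]
is nonzero. By Burnside's theorem and Lemma \ref{escape}, there is $x\in B_{d^2}$ with $z=\tr(Zx)\ne0$.

By $(a)$, the ratios $\lambda/\lambda'$ are distinct roots of unity. Those of order at most $\sqrt d$ contribute at most $\sum_{p^k\le\sqrt d}\log p\le C\sqrt d$ to $\sum_{\lambda'}\int_f\omega_v(\lambda/\lambda')$. By \eqref{cyclo}, the others contribute at most $C\sqrt d\log d$ in total. So the second formula for $Z$ gives
\[
\int_f\log|z|_v\le Cm\sqrt d\log d .
\]
The first formula for $Z$, with \eqref{crude}, \eqref{bad} and \eqref{good}, gives
\[
\int_\infty\log|z|_v\le C\log d+\tfrac12(m-1)\log(2\nu).
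\]
As $m\le2(m-1)$, these bounds contradict the product formula if $C_0$ is large.

\medskip

\emph{Part $(b)$: orders.} Every root of unity $\lambda$ factors uniquely into two roots of unity, one whose order involves only primes at most $\sqrt d$, and one whose order involves only larger primes. Denote the second factor by $\tilde\lambda$. Join two elements of $\tilde\Sigma=\{\tilde\lambda:\lambda\in\Sigma\}$ if their ratio has order less than $J$. By $(a)$, this graph is connected. We bound its diameter, assuming that it has more than one vertex.

Fix $\mu\in\tilde\Sigma$ and let $T=\{\lambda\in\Sigma:\tilde\lambda=\mu\}$. We claim that at every finite place $v$, lying above $p$,
\begin{equation}\label{fine}
\log\|P_T\|_v\le Cd^2t_v+\sum_{\lambda'\notin T}\omega_v(\mu/\tilde\lambda').
\end{equation}
If $p\le\sqrt d$, the sum in \eqref{crude} vanishes and the claim follows. If $p>\sqrt d$, use diagonalizability to write
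\[
P_T=\sum_{\lambda\in T}\prod_{\lambda'\ne\lambda}\frac{g-\lambda'}{\lambda-\lambda'} .
\]
Here $\omega_v(\lambda/\lambda')=0$ for $\lambda'\in T$, while $\omega_v(\lambda/\lambda')\le\omega_v(\mu/\tilde\lambda')$ for $\lambda'\notin T$. The ultrametric inequality gives \eqref{fine}.

Integrate \eqref{fine} and use \eqref{cyclo}. The ratios $\mu/\tilde\lambda'$ of order at least $J$ contribute at most $2d(\log J)/J$ in total. Each of the others has order greater than $\sqrt d$, so it contributes at most $C(\log d)/\sqrt d$. By Lemma \ref{proj}, at least $c\sqrt d/\log d$ eigenvalues $\lambda'$ are therefore such that $\tilde\lambda'$ is a neighbour of $\mu$.

Vertices at distance at least $3$ have no common neighbour. So the diameter of the graph is at most $C\sqrt d\log d$, and each $\tilde\lambda/\tilde\lambda'$ has order at most $J^{C\sqrt d\log d}$. By $(a)$, every prime power dividing the order of $\lambda/\lambda'$ is less than $J$. So the primes $p\le\sqrt d$ contribute a further factor of at most $J^{\sqrt d}$. \qed

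\subsection{Ranks of powers of the trace form}

\begin{lemma}\label{rank}
Let $A\subset B_n$, and assume \eqref{tv} with $t\le1$. For $k\ge0$, let $\rho(k)$ be the rank of the matrix $G_k=(\tr(gh^{-1})^k)_{g,h\in A}$. Then, for $k\ge1$,
\[
\log\rho(k)\le Cd\log^3d\cdot\log(2k).
\]
\end{lemma}

\begin{proof}
Put $\epsilon=1/(20\log d)$ and $Y=C_3d\log d$, where $C_3$ is a large constant. Let $\rho^*(x)=\max_{k\le x}\rho(k)$. Trivially $\rho(k)\le d^{2k}$. We show that for $k\ge Y$,
\begin{equation}\label{step}
\rho(k)\le\epsilon^{-1}\rho_0,\qquad\text{where }\rho_0=Yd^{2Y}\rho^*((1-\epsilon)k).
\end{equation}
Since $\log(\epsilon^{-1}Yd^{2Y})\le Cd\log^2d$, the lemma follows by iterating \eqref{step} at most $1+\epsilon^{-1}\log k$ times.

Suppose that \eqref{step} fails. Put $\rho=\rho(k)$, and let $\Delta$ be a nonzero $\rho\times\rho$ minor of $G_k$. At an infinite place, the entries of $G_k$ are scalar products of $k$-th tensor powers of matrices of Hilbert--Schmidt norm at most $\sqrt d\,e^{t_v}$. By Cauchy--Schwarz in the exterior power and Hadamard's inequality,
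\[
\log|\Delta|_v\le k\rho(\log d+2t_v).
\]
At a finite place, $\log|\Delta|_v\le2k\rho t_v$. We improve this when $v$ lies above a prime $p$ with $k/Y<p\le\epsilon k$.

Write each $g$ and each $h^{-1}$ in the basis defining $\|\cdot\|_v$, and divide it by its largest entry. This does not change the ranks of the matrices $G_j$, and it divides $|\Delta|_v$ by at most $e^{2k\rho t_v}$. The trace becomes a pairing $x\cdot y$ of integral vectors with $d^2$ coordinates. Put $f=\sum_ix_i^py_i^p$, so that $(x\cdot y)^p\equiv f\pmod p$. Let
\[
m=\lfloor k/p\rfloor<Y,\qquad\tau_p=m-\lceil\epsilon k/p\rceil\ge(1-3\epsilon)k/p .
\]
Expand $(x\cdot y)^{pm}=\big(f+((x\cdot y)^p-f)\big)^m$, and discard the terms divisible by $p^{\tau_p}$. We find integers $c_i$ such that
\[
(x\cdot y)^k\equiv\sum_{0\le i<\tau_p}c_i\,f^{m-i}\,(x\cdot y)^{k-p(m-i)}\pmod{p^{\tau_p}}.
\]
As a matrix indexed by $(g,h)$, the function $f^{m-i}$ has rank at most $d^{2Y}$. Also $k-p(m-i)\le(1-\epsilon)k$. Rank is submultiplicative under entrywise products. So the rescaled $G_k$ is congruent modulo $p^{\tau_p}$ to an integral matrix of rank at most $\rho_0<\epsilon\rho$. Expanding the minor by columns shows that the rescaled $\Delta$ is divisible by $p^{\tau_p(\rho-\rho_0)}$. Thus
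\[
\log|\Delta|_v\le2k\rho t_v-(1-4\epsilon)k\rho\,\frac{\log p}p .
\]
The product formula and Mertens' estimate now give
\[
(1-4\epsilon)(\log(\epsilon Y)-C)\le(1-4\epsilon)\sum_{k/Y<p\le\epsilon k}\frac{\log p}p\le\log d+2 .
\]
Since $\epsilon Y=C_3d/20$ and $4\epsilon\log d=1/5$, this is false for large $C_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $A$ be a set of representatives of $B_{\lfloor n/2\rfloor}$ modulo scalars, so that $|B_{\lfloor n/2\rfloor}|\le d|A|$. Let $g\ne h$ be in $A$. By Proposition \ref{spectrum}, $gh^{-1}$ is diagonalizable and its eigenvalues are roots of unity. It is not scalar, so two distinct eigenvalues have a ratio of order less than $J$. Hence, at any infinite place,
\[
|\tr(gh^{-1})|\le d-2+2\cos(\pi/J)\le d-J^{-2}.
\]
For $k=\lceil dJ^2\log(2|A|)\rceil$, the matrix $G_k$ is therefore strictly diagonally dominant, and $\rho(k)=|A|$. By Lemma \ref{rank},
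\[
\log|A|\le Cd\log^3d\cdot(\log d+\log\log(3|A|)).
\]
This implies $\log|A|\le Cd\log^4d$.
\end{proof}

\section{Proof of the statements of the introduction}\label{S7}

\subsection{Proof of Theorem \ref{main}}

The function $\sqrt d\,e^{C\sqrt{\log d}}$ is increasing and dominates $\log d$. So by Proposition \ref{reduce} it suffices to treat a reduced set $S\subset SL_d(\Qb)$. Put
\[
n=\big\lceil\exp\big(\sqrt d\,e^{C_4\sqrt{\log d}}\big)\big\rceil,\qquad M=\exp(C_0\sqrt d\log^2d),
\]
where $C_4$ is large in terms of the earlier constants. Suppose $\hh(S)\le n^{-3}$. Then Propositions \ref{spectrum}$(b)$ and \ref{small} apply.

All eigenvalues of elements of $B_n$ are roots of unity. By (F1), $R_v(S)=1$ at every finite place. If $\langle S\rangle$ preserved a positive definite Hermitian form at every infinite place, we would have $\hh(S)=0$, which (F2) excludes. So there is a complex embedding in which it preserves no such form. In this embedding Proposition \ref{growth} applies, and together with Proposition \ref{small} it gives
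\[
e^{-C_2\sqrt{\log d}}\log^2n\ \le\ \log|B_{\lfloor n/2\rfloor}|\ \le\ Cd\log^4d .
\]
This is false for large $C_4$. Hence $\hh(S)>n^{-3}$. \qed

\subsection{Proof of Theorem \ref{poly}}

$(i)$ By Proposition \ref{reduce}, we may replace $F$ by a reduced set $S$ satisfying the same hypothesis. Suppose $\hh(S)\le d^{-C_0-20}$. By Proposition \ref{spectrum}$(a)$, each $g\in B_{d^{10}}$ then has a single eigenvalue, so $\tr(g)\tr(g^{-1})=d^2$. By Lemma \ref{escape}, this identity holds on all of $\GG$. But it fails for any non scalar element of a compact subgroup of $\GG(\CC)$.

$(ii)$ Let $g\in F^k$ have an eigenvalue which is not a root of unity. Add $g$ to the subset of $F$ given by Lemma \ref{subset}. We obtain a reduced set $S\subset(F\cup\{1\})^k$ containing $g$. By Proposition \ref{spectrum}$(a)$ with $n=d^{10}$,
\[
d^{-C_0-20}<\hh(S)\le k\hh(F).\eqno\qed
\]

\subsection{Proof of Corollary \ref{schur}}

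The function $N(d)$ is non decreasing. Given $F$, apply Theorem \ref{poly}$(ii)$ to $S\cup\{1\}$, where $S$ is given by Proposition \ref{reduce}, with $k=N(d)$. This gives $\varepsilon(d)N(d)\ge d^{-C}$.

For the other inequality we use Breuillard's polynomial form of Bochi's inequality \cite{Br2}: there is an absolute integer $C'$ such that, at an infinite place, every finite set $Q$ of $d\times d$ matrices satisfies
\[
R_v(Q)\le d^{C'}\max_{k\le d^{C'}}\Lambda_v(Q^k)^{1/k}.
\]
We may assume $C'\ge2$. Suppose $1\in F$ and every element of $F^N$ has only roots of unity as eigenvalues. Put $m=\lfloor Nd^{-C'}\rfloor$, and suppose $m\ge1$. Taking $Q=F^m$ gives $R_v(F)^m\le d^{C'}$ at the infinite places. By (F1), $R_v(F)=1$ at the finite places. So $m\,\hh(F)\le C'\log d$.

If $\langle F\rangle$ is not virtually solvable, it follows that $N\le d^{C'}(1+C'\varepsilon(d)^{-1}\log d)$, and this also holds when $m=0$. This proves the second inequality. The remaining assertions follow from the two inequalities and Theorem \ref{main}. \qed

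\end{document}
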